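\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lmma}[dfn]{Lemma}
\newtheorem{ppsn}[dfn]{Proposition}
\newtheorem{crlre}[dfn]{Corollary}
\newtheorem{rmrk}[dfn]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\ot}{\otimes}
\newcommand{\pf}{\noindent{\it Proof:}\\}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\begin{center}
{\large\bf Gromov's polynomial growth theorem for quantum isometry groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We extend the polynomial growth theorems of Gromov and Trofimov to quantum isometry groups. Suppose that the quantum isometries of a connected, locally finite graph of polynomial growth act transitively. We prove that the graph has an invariant partition into finite blocks, on which the quantum isometry group acts through an ordinary, finitely generated, virtually nilpotent group. In particular, the graph is quasi-isometric to a nilpotent group. We also prove a uniform version, which applies to finite metric spaces and their compact quantum isometry groups.

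As applications, we show that no word metric on a finitely generated, torsion-free, virtually nilpotent group has genuine quantum isometries, and that finite quantum homogeneous graphs of uniformly polynomial growth have only tori as scaling limits.
\end{abstract}

\section{Introduction}

Wang \cite{wang} discovered that a finite set with at least four points has genuine quantum symmetries, and Banica \cite{banica} attached a quantum isometry group to every finite metric space. Goswami \cite{gos} extended the notion of isometric action to compact metric spaces. He showed that on a subset of Euclidean space every such action is affine, and deduced the existence of a universal one. His examples of genuine quantum isometry groups of connected spaces, based on \cite{huang}, all come from branch points. On a compact connected manifold, by contrast, smooth actions are classical \cite{gos2}, and so are actions preserving a Riemannian distance \cite{cg}.

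These rigidity theorems rest on the infinitesimal structure of the space, and discrete spaces behave very differently. A finite graph can be transitive under its quantum isometries without being vertex-transitive \cite{lmr}. Infinite graphs have been studied by Voigt \cite{voigt} and by Rollier and Vaes \cite{rv}, who made the quantum isometries of any connected, locally finite graph into a locally compact quantum group. This raises a basic question: can the {\it large scale} geometry of a space force its quantum isometries to be classical, as a smooth structure does? For ordinary isometries the model results are Gromov's theorem on groups of polynomial growth \cite{gromov} and Trofimov's extension to vertex-transitive graphs \cite{trofimov}.

We prove both theorems for quantum isometries. Let $X$ be a graph on which quantum isometries act transitively, and let $\beta(r)$ be the number of points in a ball of radius $r$. If $\beta(r)\le Cr^D$ for infinitely many $r$, then $X$ has an invariant partition into finite blocks such that every quantum isometry induces, on the set of blocks, a direct sum of ordinary permutations. These permutations form a finitely generated, virtually nilpotent group with finite stabilizers (Theorem \ref{main}). Thus all genuine quantum symmetry is confined to the blocks, and $X$ is a finite extension of a vertex-transitive graph, although no classical symmetry was assumed. Moreover, there is $M=M(C,D)$ such that the bound $\beta(r)\le Cr^D$ for $1\le r\le M$ already gives a classical quotient with blocks of diameter at most $M$ (Theorem \ref{uniform}). This form applies to finite graphs, hence to isometric actions of compact quantum groups in the sense of \cite{banica,gos}. We know of no earlier structure theorem for quantum isometries under a growth hypothesis. The closest result seems to be that of Banica, Bichon and Chenevier on circulant graphs of prime order \cite{bbc}.

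The first step follows Kleiner \cite{kleiner} in mapping $X$ to a Euclidean space by harmonic functions. We construct them as in \cite{lp}, and bound their number by the entropy method of \cite{bdky,ek,ozawa}. Quantum isometries act affinely in these coordinates, as in \cite{gos}. We show that they act classically, using the idea of quadratic independence from \cite{gos3} and a double commutator identity. The classical proof would now pass to the kernel of a homomorphism, and this is not available here. We work with the fibres of the map and all quantum isometries between them, show that the fibres are coarsely connected by a variant of Milnor's argument \cite{milnor}, and apply induction. It then remains to prove that the quantum isometries of different fibres commute with each other. The classical theorem of Gromov is used as an ingredient.

Section 2 collects the basic facts on quantum isometries, and Section 3 defines classical quotients. The two main theorems are proved in Section 4. In Section 5 we compute the quantum isometries of nilpotent Cayley graphs and draw further consequences.

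\section{Quantum isometries and their invariants}

A {\it graph} is non-empty, simple, connected and locally finite. We identify it with its vertex set, equipped with the path metric $d$, and write $B(x,r)$ for closed balls.

\begin{dfn}
A {\rm quantum isometry} $u:X\to Y$ of graphs is a family $(u_{xy})_{x\in X,y\in Y}$ of projections on a non-zero Hilbert space $\cH$ such that $\sum_y u_{xy}=1=\sum_x u_{xy}$ strongly, and
$$u_{xy}u_{x'y'}=0\quad\mbox{whenever } d(x,x')\ne d(y,y').$$
\end{dfn}

For finite $X=Y$, these are the representations of the compact quantum group $QISO(X,d)$ of \cite{banica,gos}. In general they are the quantum isomorphisms of \cite{rv}. An ordinary isomorphism gives a quantum isometry with $\cH=\mathbb C$.

Direct sums of quantum isometries are quantum isometries. So are the transpose $u^\top_{yx}=u_{xy}$ and the composite $(u*v)_{xz}=\sum_y u_{xy}\ot v_{yz}$. To {\it insert the row} $x'$ in a product means to write a factor $1$ as $\sum_{y'}u_{x'y'}$, and similarly for a column. We often use that if $p\le p'$ and $q\le q'$ are projections with $pq\ne0$, then $p'q'\neq0$. In particular, the relation ``$u_{xy}\neq0$ for some $u$'' is an equivalence relation. Its classes are the {\it quantum orbits}.

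The induction requires several graphs at once. A {\it system} $X$ is a disjoint union of graphs, called its components. A quantum isometry of the system is a quantum isometry between two components, possibly equal. The system is {\it homogeneous} if it has just one quantum orbit. Pairs of vertices are always taken within one component. A function $k$ on pairs is {\it invariant} if
$$u_{xy}u_{x'y'}\ne0\ \Longrightarrow\ k(x,x')=k(y,y')$$
for every quantum isometry $u$ of the system. A relation $R$ is invariant if its indicator function is, and we put $R(x)=\{x':(x,x')\in R\}$.

\begin{lmma}\label{inv}
Let $X$ be a homogeneous system.\\
(a) Invariant relations are closed under Boolean operations, arbitrary unions, transposition and composition. If $R$ is invariant and non-empty, then $R(y)\neq\emptyset$ for all $y$.\\
(b) If $R$ is invariant and some $R(x)$ is finite, then every invariant function takes finitely many values on $R$.\\
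(c) A complex kernel $k$ supported on pairs at bounded distance is invariant if and only if, for all $u,x,y$,
\begin{equation}\label{intertwine}
\sum_{x'}k(x,x')u_{x'y}=\sum_{y'}u_{xy'}k(y',y).
\end{equation}
Matrix products of such invariant kernels are invariant, and their row sums are constant.
\end{lmma}
\pf
(a) Transposition is handled by taking adjoints, and composition by inserting the row of the intermediate vertex. If $(x,x')\in R$, choose $u$ with $u_{xy}\ne0$ and insert the row $x'$. This gives $y'$ with $u_{xy}u_{x'y'}\ne0$, so $y'\in R(y)$.

(b) By (a), every value taken on $R$ is taken on $\{x\}\times R(x)$.

(c) If $k$ is invariant, both sides of (\ref{intertwine}) equal $\sum_{x',y'}k(x,x')u_{xy'}u_{x'y}$. For the converse, multiply (\ref{intertwine}) by $u_{xy'}$ on the left and by $u_{x'y}$ on the right. Condition (\ref{intertwine}) passes to products. Multiplying it on the left by $u_{xy'}\ne 0$ and summing over $y$ shows that the rows $x$ and $y'$ of $k$ have the same sum. \qed

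In particular $\beta(r)=|B(x,r)|$ does not depend on $x$. We put
$$D(X)=\liminf_{r\to\infty}\frac{\log\beta(r)}{\log r}.$$
If the components are infinite, then $D(X)\ge1$.

\section{Definition of classical quotients}

Let $\sim$ be an invariant equivalence relation on a homogeneous system, and let $u:A\to A'$ be a quantum isometry between components. For classes $s\subseteq A$, $t\subseteq A'$ and points $x_0\in s$, $y_0\in t$, put
$$\bar u_{st}=\sum_{y\in t}u_{x_0y}=\sum_{x\in s}u_{xy_0}.$$
The two sums agree because, by invariance, each is orthogonal to the complement of the other. So $\bar u_{st}$ is independent of $x_0$ and $y_0$, and the rows and columns of $\bar u$ sum to $1$. Let $\delta(s,s')=\min\{d(x,x'):x\in s,\,x'\in s'\}$. Using the first sum for one inequality and the second for the other, we get
\begin{equation}\label{delta}
\bar u_{st}\bar u_{s't'}\ne0\ \Longrightarrow\ \delta(s,s')=\delta(t,t').
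\end{equation}
The {\it quotient graph} $\bar A$ has the classes in $A$ as vertices, with edges given by $\delta=1$. By (\ref{delta}) and insertion, $\bar u$ respects the path metrics of the quotient graphs.

For a bijection $\varphi:\bar A\to\bar A'$, put $E_u(\varphi)=\bigwedge_s\bar u_{s,\varphi s}$. These projections are mutually orthogonal. Let $\cG$ be the set of all $\varphi$ such that $E_u(\varphi)\neq0$ for some $u$. It is a groupoid, since
\begin{equation}\label{groupoid}
E_{u^\top}(\varphi^{-1})=E_u(\varphi),\qquad E_{u*v}(\psi\varphi)\ge E_u(\varphi)\ot E_v(\psi).
\end{equation}
By (\ref{delta}), its elements preserve $\delta$, so they are isomorphisms of quotient graphs. We write $G_A$ for the group of elements of $\cG$ mapping $\bar A$ to itself.

\begin{dfn}
The relation $\sim$ is {\rm split} if $\sum_\varphi E_u(\varphi)=1$ for every quantum isometry $u$ of the system, that is, if every $\bar u$ is a direct sum of permutation matrices. It is {\rm classical} if it is split and the stabilizer in $\cG$ of each class is finite.
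\end{dfn}

For a split relation, homogeneity implies that $\cG$ is transitive on the classes. The following observation will be used to recognize split relations.

\begin{lmma}\label{recog}
Let $\sim$ be an equivalence relation whose classes $[x]$ lie within components. Suppose that for each $u$ there are non-zero projections $Q_\iota$ with sum $1$, and bijections $\varphi_\iota$ between the sets of classes, such that $Q_\iota\le\sum_{y\in\varphi_\iota[x]}u_{xy}$ for all $x$. Then $\sim$ is invariant and split, and $\cG$ consists of the bijections $\varphi_\iota$.
\end{lmma}
\pf
For each class $t$ we have $\sum_{y\in t}u_{xy}=\sum\{Q_\iota:\varphi_\iota[x]=t\}$, which depends only on $[x]$. Hence $u_{xy}u_{x'y'}=0$ if $x\sim x'$ and $y\not\sim y'$. Applying this also to $u^\top$ gives invariance, and the same formula gives the rest. \qed

We use three facts from group theory.
\begin{itemize}
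\item[(G)] A finitely generated group whose balls have at most $Cr^D$ elements for infinitely many radii $r$ is virtually nilpotent \cite{gromov,vdw}. Such a group is finitely presented and has a largest finite normal subgroup.
\item[(D)] An element of finite order with finitely many conjugates lies in a finite normal subgroup (Dicman's lemma, see \cite{robinson}).
\item[(N)] No group is a finite union of cosets of subgroups of infinite index \cite{neumann}.
\end{itemize}

\begin{lmma}\label{nilp}
Let $\sim$ be a classical relation on a homogeneous system with $D(X)<\infty$.\\
(a) Suppose that, for some $c$, the balls of radius $r\geq1$ in $\bar A$ have at most $\beta(cr)$ elements. Then $G_A$ is finitely generated, virtually nilpotent and quasi-isometric to $\bar A$.\\
(b) If the classes are finite, then (a) applies and $A$ is quasi-isometric to $\bar A$. Moreover, there is a classical relation with finite classes whose groups have no non-trivial finite normal subgroup.
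\end{lmma}
\pf
(a) The group $G_A$ acts transitively with finite stabilizers on the locally finite graph $\bar A$. So it is finitely generated and quasi-isometric to $\bar A$, and (G) applies.

(b) The classes have bounded diameter by Lemma \ref{inv}(b), which gives the first assertions. Let $N_A$ be the largest finite normal subgroup of $G_A$. Every $\varphi:\bar A\to\bar A'$ in $\cG$ conjugates $N_A$ to $N_{A'}$. By Lemma \ref{recog}, the orbits of the groups $N_A$ therefore define a coarser split relation, again with finite classes and finite stabilizers. The kernel of the action of $G_A$ on the new classes is finite and contains $N_A$, so the new group is $G_A/N_A$. \qed

\section{Structure of quantum isometry groups of polynomial growth}

\subsection{Harmonic coordinates and affine actions}

In this subsection $X$ is a homogeneous system with infinite components and $D(X)<\infty$. Let $\kappa$ be the common degree. Let $P$ be the kernel of the lazy random walk, so $P(x,x)=1/2$ and $P(x,y)=1/(2\kappa)$ for adjacent $x,y$. A function $g$ is {\it harmonic} if $Pg=g$. By Lemma \ref{inv}(c), both $P^t(x,x)$ and the entropy
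$$H_t=-\sum_yP^t(x,y)\log P^t(x,y)\le\log\beta(t)$$
are independent of $x$.

\begin{ppsn}\label{harm}
On each component $A$, bounded harmonic functions are constant. The space $V_A$ of real Lipschitz harmonic functions modulo constants is non-zero and finite dimensional. There is a free ultrafilter $\omega$, the same for all components, such that
\begin{equation}\label{ip}
\langle g,h\rangle=\lim_{t\to\omega}\frac1t\big(P^t(gh)-gh\big)(x)
\end{equation}
is independent of $x\in A$ and defines an inner product on $V_A$.
\end{ppsn}
\pf
Fix $K>D(X)$. There are infinitely many $t$ with $H_{t+1}-H_t\le K/t$, since otherwise $\log\beta(t)\ge K\log t-O(1)$. Let $\omega$ be a free ultrafilter containing the set of these $t$.

For harmonic $g,h$ put
$$\Gamma(g,h)(x)=\sum_yP(x,y)(g(y)-g(x))(h(y)-h(x))=(P(gh)-gh)(x).$$
The expression under the limit in (\ref{ip}) equals $\frac1t\sum_{s<t}P^s\Gamma(g,h)(x)$. It is bounded when $g$ and $h$ are Lipschitz. Denote the limit by $\langle g,h\rangle_x$. As a function of $x$ it is bounded and harmonic.

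Let $y$ be adjacent to $x$, and put $\mu=P^t(y,\cdot)$ and $\nu=P^{t+1}(x,\cdot)$. Then $\mu\le2\kappa\nu$. The increment $H_{t+1}-H_t$ is the $P(x,\cdot)$-average of the relative entropies of the measures $P^t(y',\cdot)$ with respect to $\nu$. Relative entropy dominates the squared Hellinger distance, so
$$\sum(\sqrt\mu-\sqrt\nu)^2\le2\kappa(H_{t+1}-H_t).$$
Since $g(y)-g(x)=\sum(\mu-\nu)(g-g(x))$, the Cauchy--Schwarz inequality gives
$$|g(y)-g(x)|^2\le4\kappa(2\kappa+1)(H_{t+1}-H_t)\,(P^{t+1}(g^2)-g^2)(x).$$
Passing to the limit, we obtain, with $K_1=4\kappa(2\kappa+1)K$,
\begin{equation}\label{grad}
|g(y)-g(x)|^2\le K_1\langle g,g\rangle_x .
\end{equation}
The right side vanishes if $g$ is bounded, so bounded harmonic functions are constant. Hence $\langle g,h\rangle_x$ is independent of $x$, and it is positive definite on $V_A$ by (\ref{grad}). If $f_1,\dots,f_n$ are orthonormal, applying (\ref{grad}) to their linear combinations gives $\sum_i|f_i(y)-f_i(x)|^2\le K_1$. Thus $\sum_i\Gamma(f_i,f_i)\le K_1$, and averaging gives $n\le K_1$.

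It remains to find a non-constant element. Let $m$ be the spectral measure of $P$ on $\ell^2(A)$ at the unit vector $e_x$. It is supported in $[0,1]$ and does not depend on $x$. It has no atom at $1$, because $A$ is infinite. Its support contains $1$, because $P^{2t}(x,x)\ge1/\beta(t)$ and $D(X)<\infty$. Put $\phi_t(x)=P^te_x$. For every $x$,
$$\sum_yP(x,y)\|\phi_t(y)-\phi_t(x)\|^2=2\int(1-\lambda)\lambda^{2t}dm=:c_t^2,$$
$$\Big\|\sum_yP(x,y)\phi_t(y)-\phi_t(x)\Big\|^2=\int(1-\lambda)^2\lambda^{2t}dm=o(c_t^2).$$
Fix $x_0$. It has a neighbour $y_0$ with $\|\phi_t(y_0)-\phi_t(x_0)\|\ge c_t$ for infinitely many $t$. Let $w_t$ be the unit vector in the direction of this difference, and put $g_t(x)=c_t^{-1}\langle\phi_t(x)-\phi_t(x_0),w_t\rangle$. These functions are $\sqrt{2\kappa}$-Lipschitz, $g_t(x_0)=0$, $g_t(y_0)\ge1$, and $Pg_t-g_t\to0$. A pointwise limit along a subsequence is the required function. \qed

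On each component $A$ choose functions $f_1,\dots,f_n$ representing an orthonormal basis of $V_A$, and write $f=(f_1,\dots,f_n):A\to\R^n$. We use the same letter on all components. The set $f(A)$ is infinite and spans $\R^n$ affinely. Fix $x_0,\dots,x_n\in A$ whose images form an affine basis.

Let $u:A\to A'$ be a quantum isometry, and let $\cH_0$ be the linear span of the ranges of its entries. This subspace is dense. By local finiteness, a vector of $\cH_0$ is killed by all but finitely many entries of any given row or column. For a real function $g$ on $A'$, the formula
$$\alpha(g)(x)=\sum_yg(y)u_{xy}$$
therefore defines a symmetric operator from $\cH_0$ to itself. Operator identities below are understood on $\cH_0$. The map $\alpha$ is multiplicative, and it commutes with $P$ by (\ref{intertwine}). Put $F_i(x)=\alpha(f_i)(x)$. For fixed $x$ these operators commute.

\begin{lmma}\label{affine}
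There are symmetric operators $\xi_i,a_{ik}$ on $\cH_0$ such that, for all $x\in A$,
\begin{equation}\label{aff}
F_i(x)=\xi_i+\sum_ka_{ik}f_k(x),\qquad\sum_ka_{ik}a_{jk}=\delta_{ij}1,\qquad\sum_i[F_i(x),a_{ik}]=0 .
\end{equation}
\end{lmma}
\pf
For adjacent $x,x'$ we have
$$F_i(x)-F_i(x')=\sum_{d(y,y')=1}(f_i(y)-f_i(y'))u_{xy}u_{x'y'}.$$
By the Cauchy--Schwarz inequality, the norm of this operator is at most $\kappa$ times the Lipschitz constant of $f_i$. So every matrix coefficient of $F_i(\cdot)$ is Lipschitz and harmonic, and is thus an affine function of $f$. This gives the first identity. The $\xi_i$ and $a_{ik}$ are real linear combinations of $F_i(x_0),\dots,F_i(x_n)$.

The $f_k$ are harmonic, so
$$\sum_{k,l}a_{ik}a_{jl}\big(P^t(f_kf_l)-f_kf_l\big)(x)=\big(P^t(F_iF_j)-F_iF_j\big)(x)=\alpha\big(P^t(f_if_j)-f_if_j\big)(x).$$
Divide by $t$ and let $t\to\omega$ to get the second identity.

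For $u^\top$ we similarly have $\sum_xf_k(x)u_{xy}=\eta_k+\sum_ib_{ki}f_i(y)$. Multiply by $u_{xy}$, on either side, and sum over $y$. This gives
$$f_k(x)1=\eta_k+\sum_ib_{ki}F_i(x)=\eta_k+\sum_iF_i(x)b_{ki}.$$
The first equality implies $\sum_ib_{ki}a_{il}=\delta_{kl}1$. Multiplying on the right by $a_{jl}$ and summing over $l$, we find $b_{kj}=a_{jk}$. The second equality is then the third identity in (\ref{aff}). \qed

\begin{lmma}\label{quadric}
No non-zero polynomial of degree at most two vanishes on $f(A)$.
\end{lmma}
\pf
Let $r=\max_jd(x_0,x_j)$. We claim that there is $c>0$ such that, for all $x\in A$ and all unit vectors $w\in\R^n$,
$$\epsilon:=\max_{y\in B(x,r)}|w\cdot(f(y)-f(x))|\ge c.$$
Choose $u:A\to A$ with $u_{x_0x}\ne0$, and put $g=w\cdot f$. The operator
$$u_{x_0x}\big(\alpha(g)(x_j)-\alpha(g)(x_0)\big)=u_{x_0x}\sum_{y\in B(x,r)}(g(y)-g(x))u_{x_jy}$$
has norm at most $\epsilon$. Each $T_k=\sum_iw_ia_{ik}$ is a linear combination of the differences $\alpha(g)(x_j)-\alpha(g)(x_0)$, with coefficients depending only on $f$ and the $x_j$. So $\|u_{x_0x}T_k\|\le C\epsilon$ for a constant $C$. But $\sum_kT_k^2=1$ by (\ref{aff}), whence $1\le nC^2\epsilon^2$. This proves the claim.

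Let $q$ be a real polynomial of degree at most two vanishing on $f(A)$. By Taylor's formula, $\nabla q(f(x))\cdot(f(y)-f(x))$ is bounded for $d(x,y)\le r$. By the claim, $\nabla q\circ f$ is bounded. It is also harmonic, so it is constant. As $f(A)$ spans affinely, $q$ is affine, and then $q=0$. \qed

\begin{ppsn}\label{euclid}
The relation $f(x)=f(x')$ is invariant and split. Each element of its groupoid is the restriction of an affine map.
\end{ppsn}
\pf
If $f(x)=f(x')$, then $F_i(x)=F_i(x')$ by (\ref{aff}), so $(f_i(y)-f_i(y'))u_{xy}u_{x'y'}=0$. This proves invariance.

The operator-valued quadratic polynomial
$$v\mapsto\Big[\xi_i+\sum_ka_{ik}v_k,\ \xi_j+\sum_ka_{jk}v_k\Big]$$
vanishes on $f(A)$, so it vanishes identically by Lemma \ref{quadric}. Fix $x$ and write $F_i=F_i(x)$. Differentiating at $v=f(x)$ gives $[F_i,a_{jk}]=[F_j,a_{ik}]$. Since the $F_i$ commute, (\ref{aff}) yields
$$\sum_i[F_i,[F_i,a_{jk}]]=\sum_i[F_i,[F_j,a_{ik}]]=\Big[F_j,\sum_i[F_i,a_{ik}]\Big]=0.$$
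Multiply by $u_{xy}$ on the left and by $u_{xy'}$ on the right. We obtain
$$|f(y)-f(y')|^2\,u_{xy}a_{jk}u_{xy'}=0 .$$
Hence $a_{jk}$ commutes with every $F_i(x)$. By (\ref{aff}), all the operators $F_i(x)$ and $F_j(x')$ commute.

Identify the classes with their images under $f$. If an operator $T$ on $\cH_0$ commutes with all $F_i(x)$, then $u_{xy}Tu_{xy'}=0$ for $f(y)\ne f(y')$, so $T$ commutes with the row $f(x)$ of $\bar u$. Using this twice, we see that all entries of $\bar u$ commute. Thus the products $Q=\prod_{j=0}^n\bar u_{f(x_j),p_j}$, for $p_j\in f(A')$, are projections with sum $1$. Let $\lambda$ be the affine map with $\lambda f(x_j)=p_j$. By (\ref{aff}), $F_i(x)Q=(\lambda f(x))_iQ$. So if $Q\neq0$, then $Q\le\bar u_{f(x),\lambda f(x)}$ for all $x$. As the columns of $\bar u$ sum to $1$, $\lambda$ maps $f(A)$ bijectively onto $f(A')$. \qed

\subsection{Main result: the polynomial growth theorem}

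We keep the hypotheses of the previous subsection for two more lemmas. The first refines the level sets of $f$ so as to get finite stabilizers and a lifting property.

\begin{lmma}\label{fibration}
There is a classical relation $\approx$, with infinitely many classes in each component, such that
\begin{itemize}
\item[{\rm(L)}] if $x\approx x'$ and $y$ lies in the same component, then there is $y'\approx y$ with $d(x',y')=d(x,y)$.
\end{itemize}
\end{lmma}
\pf
Let $\Lambda$ be the groupoid of Proposition \ref{euclid}. For vertices $x,y$ put
$$L(x,y)=\{\lambda\in\Lambda:\ u_{xy}E_u(\lambda)\ne0\mbox{ for some }u\}.$$
If $\lambda\in L(x,y)$, then $\lambda f(x)=f(y)$ and $\lambda f(x_j)\in f\big(B(y,d(x,x_j))\big)$ for all $j$. Since $\lambda$ is affine, $L(x,y)$ is finite. By (\ref{groupoid}),
$$L(y,x)=L(x,y)^{-1},\qquad L(y,z)L(x,y)\subseteq L(x,z).$$
For $x,x'$ in one component, define $x\approx x'$ to mean ${\rm id}\in L(x,x')$. This is an equivalence relation, finer than $f(x)=f(x')$, so it has infinitely many classes in each component.

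Let $\lambda\in\Lambda$ be defined on the image of the component of $x$. The set $\{y:\lambda\in L(x,y)\}$ is non-empty, is a single class, and depends only on $[x]$. Call it $\lambda[x]$. This defines an action of $\Lambda$ on the classes, in which the stabilizer of $[x]$ is $L(x,x)$. By construction $E_u(\lambda)\le\sum_{y\in\lambda[x]}u_{xy}$, so $\approx$ is classical by Lemma \ref{recog}.

For (L), choose $u$ with $u_{xx'}E_u({\rm id})\ne0$. As $E_u({\rm id})\le\sum_{y'\approx y}u_{yy'}$, some $y'\approx y$ has $u_{xx'}u_{yy'}\ne0$. \qed

We call the classes of $\approx$ {\it fibres}, and the quotient graph of a component its {\it base}. By (L), paths in the base lift to paths starting at any prescribed point of the initial fibre. So Lemma \ref{nilp}(a) applies, and the base is quasi-isometric to a finitely presented group. Consequently there is $r_0\geq1$ such that attaching discs along all closed paths of length at most $r_0$ makes the base simply connected. All bases are isomorphic, so one $r_0$ serves for all.

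\begin{lmma}\label{fibres}
For some $r$, joining distinct points of a fibre at distance at most $r$ makes each fibre a connected graph. These graphs form a homogeneous system $X'$ with $D(X')\le D(X)-1$.
\end{lmma}
\pf
Let $R_r$ be the equivalence relation generated by the pairs $x\approx x'$ with $d(x,x')\le r$. It is invariant by Lemma \ref{inv}(a).

Suppose that $R_r\ne R_{r+2}$ for all $r\ge r_0$, and put $r_j=r_0+2j$. By Lemma \ref{inv}(a), for every $x$ and $j$ there is $x'\approx x$ with $d(x,x')\le r_{j+1}$ and $(x,x')\notin R_{r_j}$. Define
$$S_0(x)=\{x\},\qquad S_{j+1}(x)=S_j(x)\cup S_j(x').$$
Inductively $S_j(x)\subseteq R_{r_j}(x)$, so each union is disjoint. Thus $S_j(x)$ has $2^j$ points, and it lies in $B(x,r_1+\dots+r_j)$. The radius is $O(j^2)$, which contradicts $D(X)<\infty$.

Hence $R_r=R_{r+2}$ for some $r\ge r_0$. Let $p,p'$ be adjacent fibres. Transport an $R_r$-class in $p$ to one in $p'$ by choosing a point of it and a neighbour of that point in $p'$. Such a neighbour exists by (L). Points at distance at most $r$ have neighbours at distance at most $r+2$, so the resulting class is independent of the choices. Transport from $p'$ to $p$ is the inverse map. Transport around a closed path of length at most $r$ is trivial, because the endpoints of a lift lie in one fibre at distance at most $r$. By the choice of $r_0$, transport around every closed path is trivial.

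Now join any $x\approx x'$ by a path in $X$. Its steps within a fibre stay in an $R_r$-class, and its other steps project to a closed path in the base. Hence $(x,x')\in R_r$, and the fibres are connected.

The path metric $d'$ of the fibres, taken to be $\infty$ between different fibres, is invariant by Lemma \ref{inv}(a). For a quantum isometry $u$ of $X$, write $b=(b_{pq})$ for the induced matrix on the bases. If $b_{pq}\ne0$, then
$$u^{pq}=(u_{xy})_{x\in p,\,y\in q}$$
is a quantum isometry of $X'$ on the space $b_{pq}\cH$. So $X'$ is homogeneous.

Finally, $\gamma(\ell)=|[x]\cap B(x,\ell)|$ is independent of $x$. The base is infinite, so $B(x,\ell)$ meets at least $\ell$ fibres, and $\beta(2\ell)\ge\ell\gamma(\ell)$. A ball of radius $\ell$ in $X'$ therefore has at most $\gamma(r\ell)\le\beta(2r\ell)/(r\ell)$ points. Since $\beta$ is monotone, $D(X')\le D(X)-1$. \qed

\begin{thm}\label{main}
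Let $X$ be a homogeneous system with $D(X)<\infty$, for example a single graph of polynomial growth on which quantum isometries act transitively. Then $X$ has an invariant equivalence relation $\simeq$ with finite classes such that:\\
(i) for every quantum isometry $u$, the matrix $\bar u$ is a direct sum of permutation matrices of isomorphisms between quotient graphs;\\
(ii) for each component $A$, the automorphisms of $\bar A$ arising in this way form a transitive group $G_A$ with finite stabilizers;\\
(iii) $G_A$ is finitely generated and virtually nilpotent, has no non-trivial finite normal subgroup, and is quasi-isometric to $A$.
\end{thm}
\pf
By Lemma \ref{nilp}(b), it suffices to find a classical relation with finite classes. If the components are finite, take them as the classes. Otherwise we argue by induction on $\lfloor D(X)\rfloor$.

Let $\approx$ and $X'$ be as above, and let $\Lambda$ now denote the groupoid of $\approx$. By induction, $X'$ has a relation $\simeq$ satisfying (i)--(iii), with groupoid $\cG'$ and groups $G'_p$. Considering the restrictions $u^{pq}$ shows that $\simeq$ is also invariant in $X$. Below, $s,s'$ are classes of $\simeq$, the matrix $\bar u$ refers to $\simeq$, and $\delta$ is computed from the metric $d$ of $X$. We write $\varphi:p\to q$ for an element of $\cG'$ mapping the classes in the fibre $p$ to those in $q$.

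Let $p,p'$ be fibres in one component. Call $\varphi:p\to q$ and $\psi:p'\to q'$ {\it compatible} if $q,q'$ lie in one component and $\delta(\varphi s,\psi s')=\delta(s,s')$ for all classes $s\subseteq p$, $s'\subseteq p'$.

\medskip
{\it Step 1. Given $\varphi$, $p'$ and $q'$, at most one $\psi:p'\to q'$ is compatible with $\varphi$.}

Suppose that $\psi_1$ and $\psi_2$ are both compatible with $\varphi$. Then $\theta=\psi_2^{-1}\psi_1\in G'_{p'}$ satisfies $\delta(s,\theta s')=\delta(s,s')$ for all $s\subseteq p$ and $s'\subseteq p'$. Let $m$ be the distance between $p$ and $p'$. By (L), every $s'\subseteq p'$ has some $s\subseteq p$ with $\delta(s,s')\le m$, and then $\delta(s,\theta^js')\le m$ for all $j$. So the $\theta$-orbit of $s'$ is finite. Stabilizers are finite, hence $\theta$ has finite order.

The classes have bounded diameter, so $\delta(s',\theta s')$ is bounded independently of $s'$. By Lemma \ref{inv}(b), $d'$ is bounded on the pairs $x\approx x'$ at bounded $d$-distance. Thus $\theta$ moves all vertices of the quotient graph of $p'$ by at most some constant, and so do its conjugates. Only finitely many elements of $G'_{p'}$ have this property. By (D) and (iii) for $X'$, we get $\theta=1$.

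\medskip
{\it Step 2. Different fibres commute.}

Fix a quantum isometry $u$ of $X$. For $\varphi:p\to q$ let $E_p(\varphi)=E_{u^{pq}}(\varphi)$, which we take to be $0$ if $b_{pq}=0$. For fixed $p$ these projections are mutually orthogonal, and
$$\sum_{\varphi:p\to q}E_p(\varphi)=b_{pq}.$$
By (\ref{delta}), $E_p(\varphi)E_{p'}(\psi)\ne0$ implies that $\varphi$ and $\psi$ are compatible. Let $\varphi_1\ne\varphi_2$ have source $p$ and targets $q_1,q_2$. If $q_1=q_2$, then Step 1, with the two fibres interchanged, gives
\begin{equation}\label{sandwich}
E_p(\varphi_1)E_{p'}(\psi)E_p(\varphi_2)=0
\end{equation}
for every $\psi$. Summing over $\psi:p'\to q'$ gives $E_p(\varphi_1)b_{p'q'}E_p(\varphi_2)=0$. This last identity also holds if $q_1\ne q_2$, because the entries of $b$ commute and $b_{pq_1}b_{pq_2}=0$. Hence each $E_p(\varphi)$ commutes with all entries of $b$.

In particular $E_{p'}(\psi)$ commutes with $b_{pq_1}$, so (\ref{sandwich}) holds for $q_1\ne q_2$ as well. Therefore all the projections $E_p(\varphi)$ and $E_{p'}(\psi)$ commute.

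\medskip
{\it Step 3. The relation $\simeq$ is classical in $X$.}

Fix a fibre $p_0$ in the source of $u$. The products $Q=E_u(\lambda)E_{p_0}(\varphi)$, with $\lambda\in\Lambda$, are projections with sum $1$. Suppose that $Q\ne0$. For each fibre $p$, Step 1 shows that exactly one $\psi_p:p\to\lambda p$ has $QE_p(\psi_p)\ne0$, and then $Q\le E_p(\psi_p)$. The maps $\psi_p$ combine to a bijection $\Phi$ with $Q\le\bar u_{s,\Phi s}$ for all $s$. So $\simeq$ is split.

By Step 1, $\Phi$ is determined by $\lambda$ and $\varphi$, independently of $u$. If $\Phi$ fixes a class $s\subseteq p_0$, then $\lambda$ fixes $p_0$ and $\varphi$ fixes $s$. This leaves finitely many possibilities, so the stabilizers are finite. \qed

\begin{rmrk}
The blocks are necessary: $S_4^+$ acts on the product of $\Z$ with a complete graph on four vertices. A growth hypothesis is necessary too. A regular tree of degree at least three has no non-trivial invariant partition into finite sets, and its automorphisms with disjoint supports give quantum isometries with non-commuting entries.
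\end{rmrk}

\subsection{A uniform version for finite metric spaces}

Gromov \cite{gromov} obtained a finitary form of his theorem by compactness. We do the same, but two further points need attention. A non-zero product of projections may vanish in a limit, and commutativity in a limit gives only approximate commutativity along the sequence. The next two lemmas deal with these points.

Let $X$ be a homogeneous graph. Two pairs $(x,x')$ and $(y,y')$ lie in the same {\it orbital} if $u_{xy}u_{x'y'}\ne0$ for some $u$ (cf.\ \cite{lmr}). Transposes and composites show that this is an equivalence relation on pairs. The invariant relations are the unions of orbitals.

\begin{lmma}\label{lower}
If $(x,x')$ and $(y,y')$ lie in an orbital $\Omega$ and $m=|\Omega(x)|$, then $\|u_{xy}u_{x'y'}\|^2\ge1/(2m)$ for some quantum isometry $u$.
\end{lmma}
\pf
Each $u$, together with a unit vector $\zeta\in u_{xy}\cH$, defines a doubly stochastic matrix $T(z,w)=\|u_{zw}\zeta\|^2$, indexed by $\Omega(x)\times\Omega(y)$. Composition of quantum isometries multiplies these matrices, and direct sums give their convex combinations. When $y=x$, any given entry can be made positive, so some such matrix $T_0$ has all entries positive. For any $T$ belonging to $(x,y)$, all entries of $T_0^jT$ tend to $1/m$. Finally, $\|u_{xy}u_{x'y'}\|^2$ is at least the $(x',y')$ entry of any matrix coming from $u$. \qed

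The following criterion involves only bounded configurations. Its proof uses insertion in the manner of \cite{schmidt}.

\begin{lmma}\label{local}
Let $\simeq$ be an invariant equivalence relation with finite classes on a homogeneous graph $X$, with quotient graph $Y$. Let $\tau$ be a function on $Y\times Y$ whose pull-back to $X$ is invariant. Let $\sigma$ be a value of $\tau$, and let $\rho\ge1$ be an integer. Suppose that, whenever $\tau(z,y)=\sigma$,\\
(i) $\tau(z,\cdot)$ is injective on $B(y,2\rho)$;\\
(ii) if $\tau(z'',\cdot)=\tau(z,\cdot)$ on $B(y,\rho-1)$, then $z''=z$.\\
Then $\simeq$ is classical.
\end{lmma}
\pf
Write $v=\bar u$. It respects $\tau$ and the metric of $Y$. Fix $y\in Y$. By Lemma \ref{inv}(a), there is $z$ with $\tau(z,y)=\sigma$. Let $a=v_{zz'}$ and $p=v_{yy'}$ satisfy $ap\ne0$, so that $\tau(z',y')=\sigma$.

Let $w\in B(y,\rho)$ and insert the row $w$ between $a$ and $p$. A non-zero term $av_{ww'}p$ has $\tau(z',w')=\tau(z,w)$ and $d(y',w')=d(y,w)$. By (i) there is exactly one such $w'$, say $g(w)$. Inserting columns shows that $g$ maps $B(y,j)$ onto $B(y',j)$ for $j\le\rho$.

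Put $q=v_{w,g(w)}$, so that $ap=aqp$. Now insert the row $y$ between $a$ and $q$. A non-zero term $av_{yy''}q$ has $\tau(z',y'')=\sigma$ and $y''\in B(y',2\rho)$, so $y''=y'$. Thus $aq=apq$. These two identities give $(ap-aq)(ap-aq)^*=0$, that is,
\begin{equation}\label{equal}
v_{zz'}v_{yy'}=v_{zz'}v_{w,g(w)}\qquad(w\in B(y,\rho)).
\end{equation}

Suppose that $v_{zz'}v_{yy'}v_{zz''}\ne0$, and let $g''$ be the map belonging to $(z'',y')$. By (\ref{equal}), this product equals $v_{zz'}v_{w,g(w)}v_{w,g''(w)}v_{zz''}$. So $g=g''$, and $z'=z''$ by (ii). Hence the rows $z$ and $y$ commute, and the non-zero products $Q=v_{zz'}v_{yy'}$ are projections with sum $1$. Let $\cA_y$ be the von Neumann algebra they generate.

By (\ref{equal}), $Q\le v_{w,g(w)}$. So $\cA_y$ contains the rows indexed by $B(y,\rho)$. By (ii), different $Q$'s give different restrictions of $g$ to $B(y,\rho-1)$, so $\cA_y$ is generated by the rows indexed by $B(y,\rho-1)$. It follows that $\cA_y=\cA_{y^*}$ for adjacent $y,y^*$. As $Y$ is connected, every entry of $v$ is a sum of $Q$'s, and $\simeq$ is split.

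An element of $\cG$ fixing $B(y,\rho-1)$ pointwise fixes $z$ by (ii), and then fixes $B(y,2\rho)$ pointwise by (i). By connectedness it is the identity. So the stabilizers are finite. \qed

\begin{thm}\label{uniform}
For all $C,D>0$ there is an integer $M\geq1$ with the following property. Every homogeneous graph, finite or infinite, with $\beta(r)\le Cr^D$ for $1\le r\le M$ has a classical equivalence relation whose classes have diameter at most $M$.
\end{thm}
\pf
Suppose not, and let $X_n$ be a counterexample for $M=n$. Let $\bX$ be the ultraproduct of the graphs $X_n$ along a free ultrafilter. It is a system whose balls have at most $Cr^D$ points for all $r\geq1$.

Let $u^n$ be quantum isometries of $X_n$. The operators $u_{xy}=(u^n_{x_ny_n})$ are projections on the ultraproduct Hilbert space, and they satisfy the orthogonality relations of a quantum isometry. Fix components $A,A'$. For $x,x'\in A$ and $y\in A'$, the identity
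$$u_{xy}=\sum_{y'\in B(y,d(x,x'))}u_{x'y'}u_{xy}$$
passes to the limit, since the number of terms is bounded. The same holds for columns. Hence every row and column of $(u_{xy})_{x\in A,y\in A'}$ sums to the projection onto the closed span of all the ranges. If this span is non-zero, we obtain a quantum isometry $A\to A'$ on it. In particular, $\bX$ is homogeneous.

Next, every invariant relation $R$ on $\bX$ on which $d$ is bounded is an ultraproduct of invariant relations $R_n$ on $X_n$. Indeed, fix $x$, write $R(x)=\{x^1,\dots,x^k\}$, and let $R_n$ be the union of the orbitals of the pairs $(x_n,x_n^j)$. By Lemma \ref{lower}, the ultraproduct of the $R_n$ is contained in $R$. Conversely, let $(y,y')\in R$ and choose $u^n$ with $u^n_{y_nx_n}\ne0$. Inserting the row $y'$ gives $u_{yx}u_{y'x^j}\ne0$ for some $j$. Hence $(y_n,y_n')\in R_n$ for almost all $n$.

Apply Theorem \ref{main} to $\bX$. Let $Y$ be the quotient graph of a component and $G$ its group. Choose $\rho$ so large that no non-trivial element of $G$ fixes a ball of radius $\rho-1$ pointwise. Fix $z\in Y$, with stabilizer $K$.

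By (D), each $h\in K\setminus\{1\}$ has a centralizer of infinite index. The condition $d(hgz,gz)\le4\rho$ puts $g^{-1}hg$ in a finite set, so it puts $g$ in a finite union of cosets of that centralizer. By (N), there is $y\in Y$ with
$$d(hy,y)>4\rho\quad\mbox{for all }h\in K\setminus\{1\}.$$
For a pair of classes at distance at most $d(z,y)+2\rho$ in a quotient graph, let $\tau$ be its $\cG$-orbit. Put $\tau=\infty$ for all other pairs. This function takes finitely many values, and its pull-back is invariant because $\simeq$ is split. Let $\sigma=\tau(z,y)$.

We check the conditions of Lemma \ref{local}. As $\cG$ is transitive on the pairs with value $\sigma$, it suffices to do so for $(z,y)$. Two points of $B(y,2\rho)$ with the same value of $\tau(z,\cdot)$ differ by some $h\in K$. Then $d(hy,y)\le4\rho$, so $h=1$. This proves (i). In (ii), we have $z''=kz$ for some $k\in G$ fixing $y$. Then $\tau(z,k^{-1}w)=\tau(z,w)$ for $w\in B(y,\rho-1)$. By (i), $k$ fixes this ball pointwise, so $k=1$.

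The relation $\simeq$ and the level sets of $\tau$ other than $\{\tau=\infty\}$ are finitely many invariant relations on which $d$ is bounded. So they are ultraproducts of invariant relations on the $X_n$. All remaining hypotheses of Lemma \ref{local}, and the bound on the diameter of the classes, are first order statements about these relations and adjacency. By \L o\'s's theorem they hold for almost all $n$. Hence almost every $X_n$ has a classical relation with classes of diameter bounded independently of $n$, a contradiction. \qed

In the language of \cite{gos}, let a compact quantum group act isometrically and ergodically on a finite graph $X$ satisfying this growth bound. Then it preserves the subalgebra $C(\bar X)\subseteq C(X)$, and acts on that subalgebra through a finite group.

\section{Computation of quantum isometries for a class of metric spaces}

Cayley graphs are taken with respect to arbitrary finite symmetric generating sets, with the group acting by left translations. For an invariant equivalence relation with finite classes on a Cayley graph, the class of the identity is a finite subgroup, since it is preserved by translation by each of its elements.

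\begin{thm}\label{cayley}
Let $G$ be an infinite, finitely generated, virtually nilpotent group. If $G$ is torsion-free, then every quantum isometry from a Cayley graph $X$ of $G$ to any graph $Y$ is a direct sum of ordinary isomorphisms. If $G$ has torsion, then some Cayley graph of $G$ has a quantum isometry with non-commuting entries.
\end{thm}
\pf
Let $u:X\to Y$ be a quantum isometry. As $X$ is vertex-transitive and every column of $u$ has a non-zero entry, the system $X\sqcup Y$ is homogeneous. It has polynomial growth, so Theorem \ref{main} applies. If $G$ is torsion-free, the class of the identity is trivial. All classes have the same size by Lemma \ref{inv}(c), so $\simeq$ is equality and $u=\bar u$.

Now let $F\ne\{1\}$ be a finite subgroup, and let $S$ be a finite symmetric generating set containing $1$. In the Cayley graph of $FSF\setminus\{1\}$, two points of a coset $gF$ have the same distance to every other vertex. Choose such a pair in each of two different cosets, and choose non-commuting projections $p,q$. Let $u$ be
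$$\begin{pmatrix}p&1-p\\1-p&p\end{pmatrix}\quad\mbox{and}\quad\begin{pmatrix}q&1-q\\1-q&q\end{pmatrix}$$
on the two pairs, and the identity elsewhere. This is a quantum isometry. \qed

For example, every word metric on $\Z^n$, on the discrete Heisenberg group, or on the fundamental group of a closed flat manifold has only classical quantum isometries.

There is a consequence in which quantum groups do not appear. For rooted graphs, let $\hom((K,k),(X,x))$ be the number of graph homomorphisms $K\to X$ sending $k$ to $x$. Extending the theorem of Man\v cinska and Roberson for finite graphs \cite{mr}, Rollier and Vaes \cite{rv} proved that a quantum isometry $X\to Y$ exists if and only if there are $x\in X$ and $y\in Y$ with
\begin{equation}\label{planar}
\hom((K,k),(X,x))=\hom((K,k),(Y,y))
\end{equation}
for all finite connected rooted planar graphs $(K,k)$. Theorem \ref{cayley} therefore gives the following.

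\begin{crlre}
Let $X$ be a Cayley graph of an infinite, finitely generated, torsion-free, virtually nilpotent group. Any graph $Y$ satisfying (\ref{planar}) for some roots $x,y$ is isomorphic to $X$.
\end{crlre}

Transitivity can be weakened if only the large scale geometry is of interest.

\begin{crlre}
Let $X$ be a graph with finitely many quantum orbits, and suppose that $|B(x,r)|\le Cr^D$ for some $x$ and infinitely many $r$. Then $X$ is quasi-isometric to a finitely generated nilpotent group.
\end{crlre}
\pf
Let $O$ be a quantum orbit. By insertion, the distance to $O$ is constant on each quantum orbit, so it is bounded by some $m$. Join distinct points of $O$ at distance at most $2m+1$. The resulting graph is connected and quasi-isometric to $X$. Quantum isometries of $X$ restrict to quantum isometries of it, so it is homogeneous. Moreover $D(O)<\infty$, and Theorem \ref{main} applies. \qed

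We end with two results on finite metric spaces. For cyclic groups of prime order, the first follows from \cite{bbc}.

\begin{thm}
(a) For all $k,c$ there is $M'$ with the following property. Let $X$ be a Cayley graph of degree at most $k$ of a finite nilpotent group of class at most $c$, whose order has no prime factor at most $M'$. Then $QISO(X,d)=C(ISO(X,d))$.\\
(b) Let $X_n$ be finite graphs on which $QISO(X_n,d)$ acts ergodically. Suppose that ${\rm diam}\,X_n\to\infty$ and that $\beta_{X_n}(r)\le Cr^D$ for all $n$ and all $r\geq1$. After rescaling to diameter one, a subsequence converges in the Gromov--Hausdorff sense to a space bi-Lipschitz equivalent to a flat torus.
\end{thm}
\pf
(a) Comparison with the free nilpotent group of rank $k$ and class $c$ gives $\beta(r)\le Cr^D$, with $C,D$ depending only on $k,c$. By Theorem \ref{uniform}, there is a classical relation whose classes have at most $M'=CM^D$ points. The class of the identity is a subgroup, so it is trivial. Hence the entries of every quantum isometry commute.

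(b) Ergodicity means that $X_n$ is homogeneous. Theorem \ref{uniform} gives vertex-transitive quotient graphs $\bar X_n$ whose metrics satisfy
$$\bar d([x],[y])\le d(x,y)\le(M+1)\,\bar d([x],[y])+M .$$
In particular $|\bar X_n|=O\big(({\rm diam}\,\bar X_n)^D\big)$. Benjamini, Finucane and Tessera \cite{bft} proved that an unbounded sequence of finite vertex-transitive graphs with such a bound has a subsequence converging, after rescaling, to a torus with an invariant Finsler metric. By the displayed inequalities, the corresponding rescaled $X_n$ are uniformly totally bounded, and any limit of them is bi-Lipschitz equivalent to that torus. \qed

\begin{rmrk}
The proof of Theorem \ref{uniform} gives no explicit value of $M$. It also uses the growth bound at all radii up to $M$. For groups, a bound at one large radius suffices for a structure theorem \cite{bgt}. We have not proved the quantum analogue of that statement.
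\end{rmrk}

\end{document}
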